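\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rank}_{\R}}
\newcommand{\nc}{\mathrm{nc}}

\begin{document}

\title{On compact Clifford-Klein forms of homogeneous spaces determined by regular subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kobayashi's conjecture on compact Clifford-Klein forms for all reductive homogeneous spaces $G/H$ such that $H$ is normalized by a maximal split torus of the semisimple group $G$. In particular, if $G$ is simple and $H$ is the semisimple part of the Levi factor of a proper, non-minimal parabolic subgroup, then $G/H$ has no compact Clifford-Klein form at all. Boche\'nski and Tralle had excluded the solvable ones. We also show that no non-compact reductive homogeneous space of a semisimple group has an amenable compact Clifford-Klein form.
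\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be a closed subgroup of a real Lie group $G$. A \emph{compact Clifford-Klein form} of $G/H$ is a quotient $\Gamma\backslash G/H$ by a discrete subgroup $\Gamma\subset G$ which acts properly and co-compactly. We ask when such a $\Gamma$ exists, and whether it can be solvable. Unless stated otherwise, $G$ is a connected linear semisimple Lie group and $G/H$ is of reductive type (Definition \ref{def:type}).

If a reductive subgroup of $G$ acts properly and co-compactly on $G/H$, then so do its co-compact lattices, which exist by \cite{bor}. The resulting forms are called \emph{standard}. Kobayashi's conjecture predicts that a space with a compact Clifford-Klein form always has a standard one (see \cite{ky,kmt}). Benoist \cite{ben} showed that $\Gamma$ cannot be nilpotent when $G/H$ is non-compact. Our starting point is the following extension of his result.

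\begin{theorem}[Boche\'nski and Tralle \cite{bt1}]\label{thm:bt}
Let $G$ be of non-compact type and let $H\neq G$ be the semisimple part of the Levi factor of a parabolic subgroup. Then no virtually solvable discrete subgroup of $G$ acts properly and co-compactly on $G/H$.
\end{theorem}

This statement restricts both $\Gamma$ and $H$. We remove each restriction separately, beginning with the one on $\Gamma$. Call $H$ \emph{regular} if it is normalized by a maximal split torus of $G$ (see Definition \ref{def:type}). The subgroups in Theorem \ref{thm:bt} are regular.

\begin{theorem}\label{thm:main}
Let $G/H$ be of reductive type with $H$ regular. The following conditions are equivalent:
\begin{enumerate}
\item $G/H$ admits a compact Clifford-Klein form;
\item $G/H$ admits a standard compact Clifford-Klein form;
\item $H$ contains a connected closed normal subgroup $G_1$ of $G$ such that $H/G_1$ is compact.
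\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:levi}
Let $G$ be simple and let $H$ be the semisimple part of the Levi factor of a parabolic subgroup $Q\ne G$. Then $G/H$ admits a compact Clifford-Klein form if and only if $Q$ is minimal. For example, there are no such forms of
$$SL(n,\mathbb K)/\bigl(SL(n_1,\mathbb K)\times\dots\times SL(n_k,\mathbb K)\bigr),\qquad \mathbb K=\R,\mathbb C,$$
where $k\ge 1$, $2\le n_i<n$ and $\sum n_i\le n$, nor of
$$Sp(n,\R)/SL(m,\R)\ \ (2\le m\le n),\qquad E_{7(7)}/E_{6(6)},\qquad E_{8(8)}/E_{7(7)}.$$
\end{corollary}

We deduce Theorem \ref{thm:main} from a statement in which no discrete group appears. Because of this, the obstruction passes from $G$ to all larger groups.

\begin{theorem}\label{thm:action}
Let $H\subset G$ be a connected semisimple regular subgroup which does not satisfy condition (3) of Theorem \ref{thm:main}. Then there is no continuous action of $G$ on a non-empty locally compact Hausdorff space whose restriction to $H$ is proper and co-compact. Consequently, if $\widehat G$ is any Lie group containing $G$ as a closed subgroup, then $\widehat G/H$ admits no compact Clifford-Klein form.
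\end{theorem}

Here $H$ need not be regular in $\widehat G$. For instance, let $m\ge2$. The theorem applies to $SL(n,\R)/(SL(m,\R)\times H')$ for every connected semisimple $H'\subset SL(n-m-1,\R)$, with $G=SL(m+1,\R)\times H'$. It also applies to $SL(V)/\rho(SL(m,\R))$ for every non-trivial representation $\rho$ of $SL(m+1,\R)$ on $V$.

Next we remove the restriction on $H$ from Theorem \ref{thm:bt}.

\begin{theorem}\label{thm:amenable}
Let $G/H$ be a non-compact homogeneous space of reductive type. If $\Gamma\backslash G/H$ is a compact Clifford-Klein form, then $\Gamma$ is not amenable. In particular, it is not virtually solvable.
\end{theorem}

Theorem \ref{thm:amenable} was obtained for most symmetric and $3$-symmetric spaces in \cite{bt2,bt3}. The general case is a short consequence of the volume formula of Tholozan \cite{tho} and a vanishing result found in Monod's paper \cite{mon}.

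Many individual cases of Corollary \ref{cor:levi} were known. The basic example is $SL(n,\R)/SL(m,\R)$, $n>m>1$. After the work of Kobayashi \cite{kob}, Zimmer, Labourie and Mozes \cite{zim,lmz,lz}, Benoist \cite{ben}, Tholozan \cite{tho} and Morita \cite{mor1}, among others, it was settled by combining two recent papers, which are the closest to ours. Kassel and Tholozan \cite{kt} proved that $\Gamma$ is an Anosov subgroup when $\rk G-\rk H=1$. By estimating its cohomological dimension they excluded several families, among them $SL(2l,\R)/SL(2l-1,\R)$ and $SO(l,l)/SL(l,\R)$ for $l\geq 3$. Kassel, Morita and Tholozan \cite{kmt} found a homotopy-theoretic obstruction and evaluated it by $K$-theory, family by family, for many classical spaces. The proof of Theorem \ref{thm:action} treats all groups and all coranks at once. It uses neither algebraic topology nor classification.

The proof reduces to the case where $H$ has corank one and commutes with a split one-parameter subgroup. An orbit of this subgroup produces a quasi-geodesic in $G/K$, which subtends a small angle at every distant point of a certain set $\Theta$. Using a root subgroup we find distant points of $\Theta$ at which the angle is not small. Several ingredients are borrowed. Lemma \ref{lem:sharp} is an elementary instance of the sharpness estimate of \cite{kt}. The use of the components of the complement of $\mu(H)$ in corank one goes back to \cite{kas}. Our ``types'' are thickenings in the sense of \cite{klp}, and the summation in Lemma \ref{lem:small} is that of Floyd \cite{flo}.

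We do not prove Kobayashi's conjecture in general. Nor do we settle the intermediate question, studied for large centralizers in \cite{zim,lmz,con}, of whether a non-compact centralizer $Z_G(H)$ always excludes compact forms when $G$ is simple and $H$ is non-compact and semisimple. Theorem \ref{thm:main} gives a positive answer when $\rk Z_G(H)=\rk G-\rk H$, and hence whenever the corank is one.

\section{Preliminaries}

We refer to \cite{kna} for structure theory and to \cite[Chapters II.8--II.10]{bh} for the geometry of symmetric spaces. Lie algebras are denoted by Gothic letters. Let $\theta$ be a Cartan involution, $\g=\kk+\p$ the Cartan decomposition, and $K\subset G$ the maximal compact subgroup with Lie algebra $\kk$. The Killing form and $\theta$ define an inner product $\langle\cdot,\cdot\rangle$ on $\g$. Fix a maximal abelian subspace $\fa\subset\p$. We write $\g_\gamma$ for the restricted root spaces, $\gamma^\vee\in\fa$ for the coroots, $s_\gamma$ for the reflections, $W$ for the Weyl group, $\Pi$ for a set of simple roots and $\fa^+$ for the closed positive chamber.

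\begin{definition}\label{def:type}
The space $G/H$ is of \emph{reductive type} if $H$ has finitely many components and $\theta$ can be chosen so that $\theta\h=\h$. The subgroup $H$ is \emph{regular} if $\theta$ and $\fa$ can be chosen so that, moreover, $[\fa,\h]\subset\h$. We always make such choices. We denote by $H_{\nc}$ the connected subgroup corresponding to the sum $\h_{\nc}$ of the non-compact simple ideals of $\h$.
\end{definition}

Connected semisimple subgroups of $G$ are closed and have finite center. For $I\subset\Pi$, let $\fl_I$ be the sum of the centralizer of $\fa$ and of the $\g_\gamma$ with $\gamma$ in the span of $I$. Let $H_I$ be the connected subgroup with Lie algebra $\h_I=[\fl_I,\fl_I]$. Up to conjugacy, the $H_I$ are the semisimple parts of the Levi factors. The intersection $\fa\cap\h_I$ is the span $\fa^I$ of the coroots of $I$. It is maximal abelian in $\h_I\cap\p$, and $I$ is a set of simple roots of $H_I$.

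We quote two results on Clifford-Klein forms.

\begin{theorem}[Benoist and Labourie \cite{bl}; see also \cite{mor2}, Section 5]\label{thm:bl}
If $G/H$ is of reductive type and the center of $\h$ contains a non-zero element of $\p$, then no compact manifold is locally modelled on $G/H$.
\end{theorem}

\begin{theorem}[Tholozan \cite{tho}]\label{thm:volume}
Let $G/H$ be of reductive type, with $H$ connected and semisimple, and put $d=\dim\p-\dim(\p\cap\h)$. There is a $G$-invariant $d$-form $\omega$ on $G/K$ with the following property. For every torsion-free discrete $\Gamma\subset G$ acting properly and co-compactly on $G/H$, there is a class $[\Gamma]\in H_d(\Gamma\backslash G/K;\Z)$ such that
$$\operatorname{vol}(\Gamma\backslash G/H)=\Bigl|\int_{[\Gamma]}\omega\Bigr|.$$
\end{theorem}

The Cartan projection $\mu:G\to\fa^+$ is defined by $g\in K\exp(\mu(g))K$. Put $|g|=\|\mu(g)\|$. This is the distance from $o=eK$ to $go$ in $G/K$, so it is symmetric and subadditive. Moreover (see \cite{kas}),
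\begin{equation}\label{eq:lip}
\|\mu(sgs')-\mu(g)\|\le |s|+|s'|\qquad(g,s,s'\in G).
\end{equation}

We identify the visual boundary of $G/K$ with the unit sphere of $\p$, and write $g\cdot\xi$ for the resulting continuous action of $G$. On $K$ it coincides with the adjoint action. The stabilizer of a unit vector $v\in\fa$ is the parabolic subgroup
$$P_v=Z_G(v)\exp\n_v,\qquad \n_v=\sum_{\gamma(v)>0}\g_\gamma ,$$
and $G\cdot v=K\cdot v$.

\begin{lemma}\label{lem:angle}
If $v,v'\in\fa$ are unit vectors and $q\in P_v$, then $\langle q\cdot v',v\rangle\ge\langle v',v\rangle$.
\end{lemma}

\begin{proof}
The angular metric $\angle=\sup_{x\in G/K}\angle_x$ on the boundary is $G$-invariant. On the boundary of the flat $\exp(\fa)o$ it is the Euclidean angle. Hence
$\angle_o(q\cdot v',v)\le\angle(q\cdot v',q\cdot v)=\angle(v',v)=\angle_o(v',v)$.
\end{proof}

For a unit vector $z\in\fa^+$ and $g=k\exp(\mu(g))k'$, where $k,k'\in K$, put
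$$m_z(g)=\min\{\beta(\mu(g))\mid\beta\in\Pi,\ \beta(z)>0\}.$$
If $m_z(g)>0$, put $\zeta_z(g)=k\cdot z$. The next estimate is standard in the theory of Anosov representations \cite{ggkw,bps}.

\begin{lemma}\label{lem:attract}
The vector $\zeta_z(g)$ does not depend on the choice of $k$. For each $r>0$ there is $B>0$ such that, whenever $|s|\le r$ and the vectors involved are defined,
$$\|\zeta_z(gs)-\zeta_z(g)\|\le Be^{-m_z(g)},\qquad \|s^{-1}\cdot\zeta_z(sg)-\zeta_z(g)\|\le Be^{-m_z(g)}.$$
\end{lemma}

\begin{proof}
Let $\ell$ be the line $\Lambda^{\dim\n_z}\n_z$ in $\Lambda^{\dim\n_z}\g$, and let $V$ be the $G$-submodule it generates, with the induced inner product. The stabilizer of $\ell$ is $P_z$. So $x\cdot z\mapsto x\ell$ is a $G$-equivariant bi-Lipschitz embedding of the compact manifold $G\cdot z$ in $\mathbb P(V)$.

The space $V$ is generated by $\ell$ under $\n_{-z}$. Therefore the weight of $\ell$ has multiplicity one, and every other weight is obtained from it by subtracting a non-empty sum of roots which are positive on $z$. It follows that the two largest singular values of $g$ on $V$ satisfy $\sigma_2(g)\le e^{-m_z(g)}\sigma_1(g)$, and that $k\ell$ is the longest axis of the image of the unit ball. This proves the first claim.

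For a unit vector $f\in V$, the component of $gf$ orthogonal to $k\ell$ has norm at most $\sigma_2(g)$. The lines corresponding to $\zeta_z(gs)$ and to $s^{-1}\cdot\zeta_z(sg)$ are each spanned by a vector $gf$ with $\|f\|=1$ and $\|gf\|\ge\sigma_1(g)/(\|s\|\,\|s^{-1}\|)$, where the norms of $s^{\pm1}$ are operator norms on $V$. So the sine of the angle between either line and $k\ell$ is at most $\|s\|\,\|s^{-1}\|e^{-m_z(g)}$.
\end{proof}

\begin{definition}
Let a Lie group act continuously on the right on a non-empty locally compact Hausdorff space $Y$. We say that $Y$ is \emph{adapted} to a closed subgroup $H$ if $H$ acts properly on $Y$ and $Y=\Omega H$ for some compact set $\Omega$.
\end{definition}

This property is unchanged if the acting group is replaced by a closed subgroup containing $H$.

\begin{lemma}\label{lem:adapted}
Let $G$ be any Lie group and let $H\subset H'$ be closed subgroups.
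\begin{enumerate}
\item A discrete subgroup $\Gamma$ acts properly and co-compactly on $G/H$ if and only if $\Gamma\backslash G$ is adapted to $H$.
\item If $H'/H$ is compact and $Y$ is adapted to $H'$, then $Y$ is adapted to $H$.
\item If $H'\subset EHE$ for a compact set $E\subset G$ and $Y$ is adapted to $H$, then $Y$ is adapted to $H'$ and $H'/H$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions in (1) say that $\Gamma\cap EHE$ is finite for every compact $E$, and that $G=\Gamma EH$ for some compact $E$. In (2) we have $H'=EH$ with $E$ compact, so $Y=\Omega EH$.

For (3), let $\Omega$ be compact and let $h'=xhx'$ with $x,x'\in E$ and $h\in H$. If $\Omega h'$ meets $\Omega$, then $\Omega Eh$ meets $\Omega E^{-1}$, which confines $h$ and $h'$ to compact sets. Thus $H'$ acts properly, and it clearly acts co-compactly. Now let $Y=\Omega H$ and fix $y\in\Omega$. For each $h'\in H'$ there is $h\in H$ with $yh'h\in\Omega$. By properness $h'h$ lies in a fixed compact subset of $H'$.
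\end{proof}

\begin{lemma}\label{lem:nc}
Let $G/H$ be of reductive type and let $\Gamma\backslash G/H$ be a compact Clifford-Klein form. Then $H/H_{\nc}$ is compact, and a torsion-free subgroup of finite index in $\Gamma$ acts properly and co-compactly on $G/H_{\nc}$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is finitely generated, since it acts properly and co-compactly on a connected manifold. By Selberg's lemma we may assume that it is torsion-free, so that $\Gamma\backslash G/H$ is a manifold. The center of $\h$ is $\theta$-stable, and by Theorem \ref{thm:bl} it lies in $\kk$. Hence $\h\cap\p\subset\h_{\nc}$ and $H/H_{\nc}$ is compact. Now apply parts (1) and (2) of Lemma \ref{lem:adapted}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:action}}

The main work lies in the following case of corank one.

\begin{theorem}\label{thm:corank}
Let $H\subset G$ be a connected semisimple subgroup with $\theta\h=\h$. Suppose that a unit vector $a\in\fa$ centralizes $\h$, that $a^\perp=\{v\in\fa\mid\langle v,a\rangle=0\}$ is contained in $\h$, and that the orbit $Wa$ has at least three elements. Then no $G$-space is adapted to $H$.
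\end{theorem}

In Subsections \ref{ss:types}--\ref{ss:contr} we keep these hypotheses and assume, for a contradiction, that $Y$ is adapted to $H$. Put $a_t=\exp(ta)$ and $K_H=K\cap H$. Note that $H\subset P_a\cap P_{-a}$.

The vector $a$ is orthogonal to $\h=[\h,\h]$, and so $a^\perp$ is maximal abelian in $\h\cap\p$. By the Cartan decomposition of $H$, every $g\in a_tH$ can be written as
\begin{equation}\label{eq:cartan}
g=k\exp(v)k',\qquad k,k'\in K_H,\quad v\in\fa,\quad \langle v,a\rangle=t.
\end{equation}
In particular $|g|\ge|t|$.

\subsection{Returns and their types}\label{ss:types}

Choose a compact set $\Omega\subset Y$ with $\Omega H=Y$ and $\Omega K=\Omega$. The set of \emph{returns}
$$R=\{g\in G\mid \Omega g\cap\Omega\ne\emptyset\}$$
satisfies $KRK=R$.

\begin{lemma}\label{lem:sharp}
There is $C\ge1$ such that
\begin{enumerate}
\item $|g|\le C(|t|+1)$ for all $t\in\R$ and $g\in R\cap a_tH$;
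\item $|g|\le C(|\langle\mu(g),b\rangle|+1)$ for all $g\in R$ and $b\in Wa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The union of the sets $\Omega a_t$, $|t|\le 1$, is compact, and $H$ acts properly. So there is $C\ge1$ with $|g|\le C$ for all $g\in R\cap a_tH$, $|t|\le1$.

Let now $g\in R\cap a_tH$ with $t$ arbitrary, and choose $y\in\Omega$ with $yg\in\Omega$. Let $m$ be the least positive integer with $m\ge|t|$. Put $x_0=e$ and $x_m=g$. For $0<j<m$ choose $x_j\in a_{jt/m}H$ with $yx_j\in\Omega$. Since $a_t$ commutes with $H$, we have $x_j^{-1}x_{j+1}\in R\cap a_{t/m}H$. Hence $|g|\le Cm$, which proves (1).

For (2) write $b=wa$. The element $\exp(w^{-1}\mu(g))$ lies in $KgK\subset R$. It also lies in $a_tH$ for $t=\langle\mu(g),b\rangle$, because $a^\perp\subset\h$. Apply (1) to it.
\end{proof}

Call a return $g$ \emph{long} if $|g|\ge 2C$. For a long return,
\begin{equation}\label{eq:gap}
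|\langle\mu(g),b\rangle|\ge |g|/(2C)\qquad\text{for all } b\in Wa.
\end{equation}
The \emph{type} of a long return $g$ is the set
$$\tau(g)=\{b\in Wa\mid\langle\mu(g),b\rangle>0\}.$$
Only finitely many types occur. By \eqref{eq:gap}, long returns $g,g'$ satisfy
\begin{equation}\label{eq:same}
\|\mu(g)-\mu(g')\|<|g|/(2C)\ \Longrightarrow\ \tau(g)=\tau(g').
\end{equation}

\begin{lemma}\label{lem:types}
There are constants $c,\varepsilon>0$ such that every type $\tau$ has the following properties.
\begin{enumerate}
\item If $\tau$ has at least two elements, then for each $b\in\tau$ there is $\beta\in\Pi$ with $s_\beta b\in\tau\setminus\{b\}$.
\item There is a unit vector $z_\tau\in\fa^+$ such that $\langle z_\tau,b\rangle\ge\varepsilon$ for $b\in\tau$, $\langle z_\tau,b\rangle\le-\varepsilon$ for $b\in Wa\setminus\tau$, and $m_{z_\tau}(g)\ge c|g|$ for all long returns $g$ of type $\tau$.
\end{enumerate}
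\end{lemma}

\begin{proof}
Let $v$ be the Cartan projection of some long return of type $\tau$.

(1) If $b\in\tau$ and $\beta(b)<0$ for some $\beta\in\Pi$, then $\langle v,s_\beta b\rangle\ge\langle v,b\rangle$, so $s_\beta b\in\tau$. Repeating this step we reach the unique element of $Wa\cap\fa^+$. Thus any two elements of $\tau$ are joined within $\tau$ by a chain of simple reflections, and (1) follows.

(2) Let $J=\{\beta\in\Pi\mid s_\beta\tau=\tau\}$, and let $W_J$ be generated by the $s_\beta$, $\beta\in J$. If $\beta\in\Pi\setminus J$, there is $b\in Wa$ such that exactly one of $b$ and $s_\beta b$ lies in $\tau$. For any long return $g$ of type $\tau$, \eqref{eq:gap} then gives
\begin{equation}\label{eq:root}
|g|/C\le|\langle\mu(g),b-s_\beta b\rangle|=\beta(\mu(g))\,|\langle\beta^\vee,b\rangle|\le\beta(\mu(g))\,\|\beta^\vee\|.
\end{equation}

Put $z=\sum_{w\in W_J}wv$. Since $W_J$ preserves $\tau$, the number $\langle z,b\rangle$ is positive for $b\in\tau$ and negative for $b\in Wa\setminus\tau$. We have $\beta(z)=0$ for $\beta\in J$. For $\beta\in\Pi\setminus J$ and $w\in W_J$, the difference $w^{-1}\beta-\beta$ is a non-negative combination of elements of $J$, so $\beta(wv)\ge\beta(v)>0$. Thus $z\in\fa^+$, and the simple roots positive on $z$ are exactly those outside $J$. Take $z_\tau=z/\|z\|$. The bound on $m_{z_\tau}$ is \eqref{eq:root}. The constants can be chosen uniformly because there are finitely many types.
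\end{proof}

For a long return $g$ of type $\tau$ we abbreviate $\zeta_{z_\tau}(g)$ to $\zeta(g)$. Combining \eqref{eq:lip}, \eqref{eq:same} and Lemmas \ref{lem:attract} and \ref{lem:types}, we obtain a constant $B$ with the following property. If $g,g'\in R$ satisfy $|g|,|g'|>4C^2$ and $|g^{-1}g'|\le2C$, then
\begin{equation}\label{eq:step}
\tau(g)=\tau(g')\qquad\text{and}\qquad\|\zeta(g)-\zeta(g')\|\le Be^{-c|g|}.
\end{equation}

\subsection{A quasi-geodesic and its two ends}

Fix $y\in\Omega$ and put
$$\Theta=\{p\in G\mid yp\in\Omega\}.$$
Then $\Theta\subset R$, and $p^{-1}p'\in R$ for all $p,p'\in\Theta$. Since $Y=\Omega H$, the set $\Theta$ meets every coset $xH$. For each $n\in\Z$ choose $g_n\in\Theta\cap a_nH$. By \eqref{eq:cartan} and Lemma \ref{lem:sharp},
\begin{equation}\label{eq:track}
|g_n|\ge|n|,\qquad |g_n^{-1}g_{n'}|\ge|n-n'|,\qquad |g_n^{-1}g_{n+1}|\le2C.
\end{equation}

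By \eqref{eq:step}, as $n\to\pm\infty$ the type $\tau(g_n)$ is eventually equal to some $\tau^\pm$, and $\zeta(g_n)$ converges to some $\zeta^\pm$. Let $p\in\Theta$. Then \eqref{eq:lip}, \eqref{eq:same} and the second estimate of Lemma \ref{lem:attract} show that, as $n\to\pm\infty$,
\begin{equation}\label{eq:base}
\tau(p^{-1}g_n)=\tau^\pm\ \text{ eventually},\qquad \zeta(p^{-1}g_n)\to p^{-1}\cdot\zeta^\pm .
\end{equation}

\begin{lemma}\label{lem:ends}
There are $k^\pm\in K_H$ and $w_\pm\in W$ such that
$$\zeta^\pm=k^\pm\cdot (w_\pm z_{\tau^\pm}),\qquad w_+^{-1}a\in\tau^+,\qquad w_-^{-1}a\notin\tau^-.$$
\end{lemma}

\begin{proof}
By \eqref{eq:cartan}, $g_n=k_n\exp(w_n\mu(g_n))k_n'$ with $k_n,k_n'\in K_H$, $w_n\in W$ and $\langle\mu(g_n),w_n^{-1}a\rangle=n$. For $|n|$ large, $\zeta(g_n)=k_n\cdot(w_nz_{\tau(g_n)})$, and $w_n^{-1}a\in\tau(g_n)$ exactly when $n>0$. At each end pass to a subsequence along which $w_n$ is constant and $k_n$ converges.
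\end{proof}

For $p\in G$ put $\delta(p)=\min_{n\in\Z}|p^{-1}g_n|$.

\begin{lemma}\label{lem:small}
There is $D>0$ such that, if $p\in\Theta$ and $\delta(p)\ge D$, then
$$\tau^+=\tau^-\qquad\text{and}\qquad\|p^{-1}\cdot\zeta^+-p^{-1}\cdot\zeta^-\|<2\varepsilon.$$
\end{lemma}

\begin{proof}
Let the minimum $\delta=\delta(p)$ be attained at $n_0$. By \eqref{eq:track},
$$|p^{-1}g_n|\ge\max\{\delta,\ |n-n_0|-\delta\}\ge\tfrac13(\delta+|n-n_0|).$$
If $\delta>4C^2$, then \eqref{eq:step} applies to the returns $p^{-1}g_n$ and $p^{-1}g_{n+1}$ for every $n\in\Z$. So they all have the same type, and \eqref{eq:base} yields $\tau^+=\tau^-$ and
$$\|p^{-1}\cdot\zeta^+-p^{-1}\cdot\zeta^-\|\le Be^{-c\delta/3}\sum_{j\in\Z}e^{-c|j|/3}.$$
The right-hand side tends to $0$ as $\delta\to\infty$.
\end{proof}

\subsection{Distant points and the proof of Theorem \ref{thm:corank}}\label{ss:contr}

\begin{lemma}\label{lem:far}
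Let $\gamma$ be a root with $\gamma(a)>0$, let $0\neq X\in\g_{-\gamma}$ and let $k\in K_H$. For $s>0$ choose $p_s\in\Theta\cap k\exp(sX)H$. Then $\delta(p_s)\to\infty$ as $s\to\infty$.
\end{lemma}

\begin{proof}
All the $p_s$ and $g_n$ lie in the closed subgroup $P_{-a}$. The continuous homomorphism
$$\chi:P_{-a}\to\R,\qquad\chi(q)=\log\bigl|\det\Ad(q)|_{\n_{-a}}\bigr|$$
vanishes on the semisimple group $H$ and on $\exp(\R X)$, while $\chi(a_1)\neq0$. Thus $\chi(p_s^{-1}g_n)=n\chi(a_1)$.

Suppose that $|p_s^{-1}g_{n(s)}|$ stays bounded along a sequence $s\to\infty$. Then $n(s)$ stays bounded, and hence so does $p_s$. This is impossible, since
$$\Ad(p_s)a=\Ad(k)\bigl(a+s\gamma(a)X\bigr).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corank}]
We find a point which violates Lemma \ref{lem:small}, in three steps.

\medskip\noindent{\bf Step 1.} By Lemma \ref{lem:far}, applied to any root positive on $a$, the function $\delta$ is unbounded on $\Theta$. So Lemma \ref{lem:small} gives $\tau^+=\tau^-$. Call this type $\tau$. Since $Wa$ has at least three elements, one of $\tau$ and $Wa\setminus\tau$ has at least two. Replacing $a$ by $-a$ and $g_n$ by $g_{-n}$ preserves all our hypotheses and replaces $\tau$ by $-(Wa\setminus\tau)$. We may therefore assume that $\tau$ has at least two elements.

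In the notation of Lemma \ref{lem:ends}, put $z^\pm=w_\pm z_\tau$ and $b=w_+^{-1}a\in\tau$. By Lemma \ref{lem:types}(1) there is $\beta\in\Pi$ with $\beta(b)\ne0$ and $s_\beta b\in\tau$. Let $\gamma$ be the one of the two roots $\pm w_+\beta$ which is positive on $a$. Then $\langle s_\gamma z^+,a\rangle=\langle z_\tau,s_\beta b\rangle$, and Lemma \ref{lem:types}(2) gives
\begin{equation}\label{eq:signs}
\langle z^+,a\rangle\ge\varepsilon,\qquad\langle s_\gamma z^+,a\rangle\ge\varepsilon,\qquad\langle z^-,a\rangle\le-\varepsilon .
\end{equation}

\noindent{\bf Step 2.} Let $0\ne X\in\g_{-\gamma}$ and $u=\exp(sX)$ with $s>0$. We claim that
\begin{equation}\label{eq:cells}
u^{-1}\cdot z^+\in P_a\cdot z^+\ \cup\ P_a\cdot (s_\gamma z^+).
\end{equation}
If $\gamma(z^+)\le0$, then $u$ fixes $z^+$ and the claim is clear. Suppose that $\gamma(z^+)>0$. The vectors $X$ and $\theta X\in\g_\gamma$ generate a copy of $\mathfrak{sl}(2,\R)$. The Bruhat decomposition of $SL(2,\R)$ gives $u^{-1}=u_1mu_2$, where $u_1,u_2\in\exp(\R\,\theta X)$ and $m$ normalizes $\fa$ and induces $s_\gamma$ on it. Both $u_1$ and $u_2$ lie in $P_a\cap P_{z^+}$. Hence $u^{-1}\cdot z^+=u_1\cdot(s_\gamma z^+)$, which proves \eqref{eq:cells}.

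\medskip\noindent{\bf Step 3.} Choose $p=k^+uh\in\Theta$ with $h\in H$. By Lemma \ref{lem:far} we have $\delta(p)\ge D$ if $s$ is large. Now $p^{-1}\cdot\zeta^+=h^{-1}u^{-1}\cdot z^+$ and $h\in P_a$. So \eqref{eq:cells}, \eqref{eq:signs} and Lemma \ref{lem:angle} give
$$\langle p^{-1}\cdot\zeta^+,a\rangle\ge\varepsilon.$$
On the other hand, $p^{-1}\cdot\zeta^-=p^{-1}k^-\cdot z^-$ and $p^{-1}k^-\in P_{-a}$. Lemma \ref{lem:angle}, applied with $v=-a$, gives
$$\langle p^{-1}\cdot\zeta^-,a\rangle\le\langle z^-,a\rangle\le-\varepsilon.$$
Thus $\|p^{-1}\cdot\zeta^+-p^{-1}\cdot\zeta^-\|\ge2\varepsilon$, contrary to Lemma \ref{lem:small}.
\end{proof}

\subsection{Reduction to corank one and completion of proof}

\begin{lemma}\label{lem:levi}
If some $G$-space is adapted to $H_I$, then $I$ is a union of connected components of the Dynkin diagram of $\Pi$.
\end{lemma}

\begin{proof}
Otherwise there are adjacent simple roots $\alpha\notin I$ and $\beta\in I$. The group $S=H_{I\cup\{\alpha\}}$ contains $H_I$, and by restriction we obtain an $S$-space adapted to $H_I$. Let $a\in\fa^{I\cup\{\alpha\}}$ be a vector on which all roots of $I$ vanish, of unit length for the Killing form of $S$. It centralizes $\h_I$, and its orthogonal complement in $\fa^{I\cup\{\alpha\}}$ is $\fa^I\subset\h_I$. Since $\alpha(a)\ne0$ and $\beta(\alpha^\vee)\ne0$, the three vectors
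$$a,\qquad s_\alpha a=a-\alpha(a)\alpha^\vee,\qquad s_\beta s_\alpha a=s_\alpha a+\alpha(a)\beta(\alpha^\vee)\beta^\vee$$
are distinct. This contradicts Theorem \ref{thm:corank} for the pair $H_I\subset S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:action}]
Let $H$ be connected, semisimple and regular, and let $Y$ be a $G$-space adapted to $H$. We show that $H_{\nc}$ is normal in $G$. This gives condition (3), because $H/H_{\nc}$ is compact. Derivations of $\h$ preserve its ideals, so $H_{\nc}$ is regular too. By Lemma \ref{lem:adapted}(2) we may assume that $H=H_{\nc}$.

Each $v\in\fa$ acts on $\h$ as $\operatorname{ad}v_H$ for a unique $v_H\in\h$. Uniqueness implies that $v_H\in\p$ and $[\fa,v_H]=0$, so $v_H\in\fa$. Hence $\fa=\fa_H\oplus\fa_Z$, where $\fa_H=\fa\cap\h$ and $\fa_Z$ centralizes $\h$. This sum is orthogonal.

Choose the chamber $\fa^+$ so that it contains a generic element of $\fa_Z$. The centralizer of $\fa_Z$ is then $\fl_I$ for some $I\subset\Pi$, and $\h\subset\h_I$. The roots of $I$ vanish on $\fa_Z$, so
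$$\fa_H\subset\fa^I\subset\fa_Z^\perp=\fa_H.$$
Therefore $H_I\subset K\exp(\fa_H)K\subset KHK$. By Lemma \ref{lem:adapted}(3), $Y$ is adapted to $H_I$ and $H_I/H$ is compact.

Compactness means that the symmetric space of $H_I$ lies in a bounded neighborhood of the totally geodesic symmetric space of $H$. The two spaces then coincide, that is, $\h\cap\p=\h_I\cap\p$. This subspace generates both $\h$ and $(\h_I)_{\nc}$, so these algebras are equal. By Lemma \ref{lem:levi}, $I$ is a union of components of the Dynkin diagram. Hence $\h=(\h_I)_{\nc}$ is the sum of the corresponding simple ideals of $\g$.

Finally, if $\Gamma\backslash\widehat G/H$ is a compact Clifford-Klein form, then $\Gamma\backslash\widehat G$ is a $G$-space adapted to $H$ by Lemma \ref{lem:adapted}(1). This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:levi}]
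Assume (1). By Lemma \ref{lem:nc}, $H/H_{\nc}$ is compact and $G/H_{\nc}$ has a compact Clifford-Klein form. Theorem \ref{thm:action}, applied to the regular subgroup $H_{\nc}$, gives (3).

Assume (3), and write $G$ as an almost direct product $G_1G_2$. The semisimple group $G_2$ acts transitively on $G/G_1$ with finite stabilizers, and the map $G/G_1\to G/H$ is proper. So $G_2$ acts properly and co-compactly on $G/H$, which gives (2). Clearly (2) implies (1).

If $G$ is simple and $I\ne\Pi$, then $H_I$ satisfies (3) exactly when it is compact, that is, when $I=\emptyset$. This is the corollary.
\end{proof}

\section{Proof of Theorem \ref{thm:amenable}}

Let $G=KAN$ be the Iwasawa decomposition, $M=Z_K(\fa)$, and $P=MAN$ the minimal parabolic subgroup. The following lemma is the version for differential forms of \cite[Corollary 3.2]{mon}. We include a proof.

\begin{lemma}\label{lem:primitive}
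Every $G$-invariant form $\omega$ of positive degree on $G/K$ has a $P$-invariant primitive.
\end{lemma}

\begin{proof}
Invariant forms on a symmetric space are closed. Identifying $G/K$ with $AN$, we regard $\omega$ as a cocycle in the complex $\Lambda(\fa+\n)^*$ of left-invariant forms. Take $v$ in the interior of $\fa^+$. The Lie derivative $L_v=d\iota_v+\iota_vd$ is diagonalizable on this complex, commutes with $d$, and has kernel $\Lambda\fa^*$. Decompose $\omega=\sum_t\omega_t$ with $L_v\omega_t=t\omega_t$. Each $\omega_t$ is closed, so $\omega_t=d(\iota_v\omega_t/t)$ for $t\ne0$.

The component $\omega_0$ is the restriction of $\omega$ to $\fa$, and is therefore $W$-invariant. For a root $\gamma$, the form $\iota_{\gamma^\vee}\omega_0$ changes sign under $s_\gamma$. It also descends to $\fa/\R\gamma^\vee$, on which $s_\gamma$ acts trivially. So it is zero. The coroots span $\fa$ and the degree is positive, hence $\omega_0=0$.

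Thus $\omega$ has an $AN$-invariant primitive. Its average over the compact group $M$, which normalizes $AN$, is $P$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:amenable}]
Suppose that $\Gamma$ is amenable. By Lemma \ref{lem:nc} we may assume that $\Gamma$ is torsion-free and that $H$ is connected and semisimple. Since $G/H$ is non-compact, the form $\omega$ of Theorem \ref{thm:volume} has positive degree. Let $\eta$ be a $P$-invariant primitive of $\omega$. The form $(g^{-1})^*\eta$ depends only on $gP$, and it is again a primitive of $\omega$.

By amenability, $\Gamma$ preserves a probability measure $\nu$ on the compact space $G/P$. Then
$$\bar\eta=\int_{G/P}(g^{-1})^*\eta\;d\nu(gP)$$
is a smooth $\Gamma$-invariant form with $d\bar\eta=\omega$. So $\omega$ is exact on $\Gamma\backslash G/K$, and Theorem \ref{thm:volume} gives $\operatorname{vol}(\Gamma\backslash G/H)=0$, a contradiction.
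\end{proof}

\end{document}
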